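\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\Sm}{\mathsf{S}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The optimal scale in the metric cotype inequality\\ for Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B80, 46B85, 46B07}

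\begin{abstract}
We determine the scales $m$ at which the metric cotype $q$ inequality on $\Z_m^n$ holds in all Banach spaces of Rademacher cotype $q$. For every $q\ge2$ and $\eta>0$ it holds, with a constant independent of $n$, for all even $m\ge n^{\frac12+\eta}$. The previous bound, due to Giladi, Mendel and Naor, was $m\gtrsim n^{1+\frac1q}$. Conversely, for every $q\ge2$ we construct a space of cotype $q$ in which it fails whenever $m\le n^{\frac12+o(1)}$. This disproves the sharp metric cotype conjecture in its remaining case, $q=2$. We also show that the optimal constant behaves like an integer power of the Rademacher cotype constant, and we find the scales at which this power jumps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\|\cdot\|_X)$ be a Banach space and $q\in[2,\infty)$. For $n\in\N$ and an even integer $m\ge2$, let $\Gamma_q(X;n,m)$ be the least $\Gamma$ such that every $f:\Z_m^n\to X$ satisfies
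\begin{equation}\label{eq:metric}
\sum_{j=1}^n\E_x\Big\|f\Big(x+\frac m2e_j\Big)-f(x)\Big\|_X^q\le\Gamma^qm^q\,\E_{x,\e}\|f(x+\e)-f(x)\|_X^q .
\end{equation}
Here $x\in\Z_m^n$ and $\e\in\{-1,0,1\}^n$ are uniformly distributed. The Rademacher cotype constant $C_q(X)$ is the least $C$ such that for all $k\in\N$ and $x_1,\dots,x_k\in X$,
\begin{equation}\label{eq:cotype}
\sum_{i=1}^k\|x_i\|_X^q\le C^q\,\E_{\e\in\{-1,1\}^k}\Big\|\sum_{i=1}^k\e_ix_i\Big\|_X^q .
\end{equation}
We say that $X$ has cotype $q$ if $C_q(X)<\infty$.

Mendel and Naor~\cite{MN08} introduced~\eqref{eq:metric} and proved that $X$ has cotype $q$ if and only if $\sup_n\Gamma_q(X;n,m_n)<\infty$ for some sequence $(m_n)$. The strength of the resulting obstructions to embeddings depends on how small $m_n$ can be. They showed that $m_n\gtrsim n^{1/q}$ is always necessary, and that $m_n\asymp n^{1/q}$ suffices if $X$ has nontrivial type. For general $X$ they needed $m_n\asymp n^{2+1/q}$. Giladi, Mendel and Naor~\cite{GMN11} lowered this to $n^{1+1/q}$, which to our knowledge has remained the best general bound. The \emph{sharp metric cotype conjecture}~\cite{MN08,GMN11} asserts that $m_n\asymp n^{1/q}$ suffices for every space of cotype $q$.

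The sharp scale is now known for $q$-barycentric metric spaces~\cite{EMN19}, for $L_1$~\cite{CWX26} and for the trace class $S_1$~\cite{JLW26}. In the other direction, Cheng and Liu~\cite{CL26} recently proved that the Lipschitz-free space over the $\theta$-snowflake of any metric space has cotype $q$ when $\theta<1-2/q$. Applying this to $\Z_m^n$ shows that the conjecture is false for $q>2$, and that no exponent smaller than $\frac12$ works for all spaces of cotype $q$. Their examples say nothing about $q=2$. Thus the best exponent was known only to lie between $\frac12$ and $1+\frac1q$. We settle the matter for every $q$, including the endpoint.

\begin{theorem}\label{thm:main}
Let $q\ge2$ and let $(m_n)_{n=1}^\infty$ be positive even integers. Then $\sup_n\Gamma_q(X;n,m_n)<\infty$ for every Banach space $X$ of cotype $q$ if and only if
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\frac{\log m_n}{\log n}>\frac12 .
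\end{equation}
\end{theorem}

Theorem~\ref{thm:main} follows from two matching estimates. For $r\in\N$ define
\begin{equation}\label{eq:eta}
\eta_r\stackrel{\mathrm{def}}{=}\Big(2\sum_{i=1}^r(q/2)^i\Big)^{-1},\qquad\text{so that}\qquad \eta_1=\frac1q,\quad\frac1{\eta_{r+1}}=q+\frac q{2\eta_r}.
\end{equation}
These numbers decrease to $0$. For $q=2$ we have $\eta_r=1/(2r)$.

\begin{theorem}\label{thm:upper}
There is a universal constant $K$ such that for every Banach space $X$ of cotype $q\ge2$, all $r,n\in\N$ and every even $m\ge2$,
\[
\Gamma_q(X;n,m)\le\big(KC_q(X)\big)^r\bigg(1+\frac{n^{\frac12+\eta_r}\log^r(en)}{m}\bigg).
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $q\ge2$ and $T\ge1$ there is a Banach space $X$ with $C_q(X)\lesssim_qT$ and the following property. If $r\in\N$, $0<\eta<\eta_r$ and $n\ge n_0(q,T,r,\eta)$, then
\[
\Gamma_q(X;n,m)\gtrsim_qT^{r+1}\qquad\text{for every even } 2\le m\le n^{\frac12+\eta}.
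\]
\end{theorem}

If~\eqref{eq:liminf} holds, apply Theorem~\ref{thm:upper} with $r$ large. If it fails, then for each $r$ we have $m_n\le n^{(1+\eta_r)/2}$ for infinitely many $n$, and Theorem~\ref{thm:lower} with $T=2$ gives $\sup_n\Gamma_q(X;n,m_n)=\infty$. This proves Theorem~\ref{thm:main}. The two estimates also show that if $m\asymp n^{1/2+\eta}$ with $\eta_{r+1}<\eta<\eta_r$, then the worst case of $\Gamma_q(X;n,m)$, as $n\to\infty$, is of order $C_q(X)^{r+1}$, up to factors depending only on $q$ and $r$.

\medskip
\noindent{\bf Notation.} We write $\lesssim$ for an inequality up to a universal factor, and $\lesssim_q$ if the factor may depend on $q$. Also $[n]=\{1,\dots,n\}$, $q'=q/(q-1)$, and $\delta_x$ is the point mass at $x$. The letters $g,g_i$ denote standard Gaussian variables, and $G,G'$ are independent standard Gaussian vectors in $\R^n$.

\subsection{Iterated smoothing}
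The proofs in~\cite{MN08,GMN11} convolve $f$ with a kernel and then apply~\eqref{eq:cotype} once. The same idea, in a continuous setting, goes back to Bourgain~\cite{Bou87}; see also~\cite{Beg99}. It is shown in~\cite{GMN11} that such a ``smoothing and approximation scheme'' cannot go below $m\asymp n^{1/2+1/q}$. The case $r=1$ of Theorem~\ref{thm:upper} reaches this barrier up to a logarithm.

To pass it we apply~\eqref{eq:cotype} repeatedly. We split the coordinates into $N$ blocks and smooth $f$ along the diagonals of all blocks but the first. This moves points only by about $\sqrt N$. By cotype, the smoothed function has Lipschitz constant $O(N^{-1/q})$ in the variables of the first block, at distances beyond roughly $\sqrt N$. We then face the original problem in dimension $n/N$, and we iterate. Each round costs a factor of $C_q(X)$.

\subsection{A lower bound for arbitrary proofs}
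Theorem~\ref{thm:lower} says that each of these factors is really lost. In particular, below the exponent $\frac12+\frac1q$ no argument can give a bound that is linear in $C_q(X)$.

The space is built from a chain of seminorms. The $\ell$th seminorm is defined by test functions that are localized near a few points and otherwise depend on few coordinates. We show that it satisfies the cotype inequality if the $(\ell+1)$st seminorm is used on the right hand side, up to small errors. A geometrically weighted sum of the seminorms then has cotype $q$.

Two ingredients are borrowed. Lemma~\ref{lem:lift} is a localized endpoint form of the estimate of Cheng and Liu~\cite{CL26}, and it uses the Riesz products and dyadic decomposition of their proof. The random weights in~\eqref{eq:Lambda} are a variant of the max-stable embedding of $\ell_q^n$ into $\ell_\infty^n$; see~\cite{And17}.

\subsection{Consequences for embeddings and an open problem}
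Let $[k]_\infty^n$ be the grid $\{0,\dots,k\}^n$ with the $\ell_\infty$ metric, and let $q_X$ be the infimum of those $q\ge2$ for which $X$ has cotype $q$.

\begin{corollary}\label{cor:embed}
Let $Y$ be a Banach space.
\begin{enumerate}
\item If $Y$ has cotype $q$, $\eta>0$ and $k\ge n^{1/2+\eta}$, then every embedding of $[k]_\infty^n$ into $Y$ has distortion at least $c\,n^{1/q}$, where $c=c(q,\eta,C_q(Y))>0$.
\item If $Y$ has cotype $q$, $q<p\le\infty$, and $(\ell_p,\|x-y\|_p^\theta)$ embeds bi-Lipschitzly into $Y$, then $\theta\le(\frac12-\frac1q)/(\frac12-\frac1p)$.
\item If $q_Y=2$ and a Banach space $X$ embeds quasisymmetrically into $Y$, then $q_X=2$.
\end{enumerate}
\end{corollary}

Part (1) was proved by Bourgain~\cite{Bou87} for $k\ge n^{1+1/q}$. For $p=\infty$, part (2) shows that the threshold $1-2/q$ of~\cite{CL26} is optimal among all spaces of cotype $q$. For $q=2$, it shows that no snowflake of $\ell_p$, $p>2$, embeds into a space of cotype $2$. Part (3) removes the assumption of nontrivial type from~\cite{Nao12} when $q_Y=2$.

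\begin{proof}
For (1), take $m=2k$ and apply Theorem~\ref{thm:upper} to the composition of the embedding with $x\mapsto(\min\{x_j,m-x_j\})_{j=1}^n$. This map sends edges to pairs at distance at most $1$, and it sends $x$ and $x+\frac m2e_j$ to points at average distance $\gtrsim m$.

For (2), take $m\asymp n^{1/2+\eta}$ and compose the embedding with $x\mapsto(e^{2\pi\sqrt{-1}x_j/m})_{j=1}^n\in\ell_p^{2n}$. The resulting map $f$ satisfies, for all $x,\e,j$,
\begin{equation}\label{eq:ratio}
\|f(x+\e)-f(x)\|_Y\le c\,(n^{1/p}/m)^\theta\big\|f\big(x+\tfrac m2e_j\big)-f(x)\big\|_Y,
\end{equation}
with $c$ independent of $n$. Theorem~\ref{thm:upper} gives $n^{1/q}=O(m(n^{1/p}/m)^\theta)$. Let $n\to\infty$ and then $\eta\to0$.

For (3), suppose that $p=q_X>2$. Then $X$ contains the spaces $\ell_p^{2n}$ uniformly~\cite{MP76}. A quasisymmetric embedding of a connected space has a modulus that is $O(t^\theta)$ on $(0,1]$ for some $\theta>0$~\cite[Thm.~11.3]{Hei01}. So~\eqref{eq:ratio} holds again, and $\theta$ obeys the bound in (2) for every $q\in(2,p)$. Letting $q\to2$ gives a contradiction.
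\end{proof}

Our results do not decide the following question.

\begin{ques}
Can $c_0$ embed coarsely into a Banach space of cotype $2$?
\end{ques}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Fix $C\ge1$. Call a continuous seminorm on $\ell_1(\Z^n)$ \emph{admissible} if it satisfies~\eqref{eq:cotype} with constant $C$ and is invariant under the translations and the signed coordinate permutations of $\Z^n$. For an integer $t\ge0$, let $\lambda(t,n)$ be the supremum of $\|\delta_{te_1}-\delta_0\|$ over the admissible seminorms that satisfy
\begin{equation}\label{eq:normalized}
\|\delta_v-\delta_0\|\le1\qquad\text{for all }v\in\{-1,0,1\}^n .
\end{equation}
Clearly $\lambda(t,n)\le t$. One round of smoothing gives the following recursion, which we prove in Section~\ref{sec:step}.

\begin{lemma}\label{lem:step}
Let $N\in[n]$ and $h=\lceil\sqrt N\log(eN)\rceil$. Then for every integer $t\ge0$,
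\[
\lambda(t,n)\lesssim h+ChN^{-1/q}\,\lambda\Big(\Big\lfloor\frac t{2h}\Big\rfloor,\Big\lfloor\frac nN\Big\rfloor\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $\sigma_r=\frac12-\frac1q+\eta_r$. Then $\sigma_1=\frac12$, and~\eqref{eq:eta} gives $\sigma_r=(1+2\eta_r)\sigma_{r+1}$. We claim that for a universal constant $K_0$,
\begin{equation}\label{eq:induction}
\lambda(t,n)\le(K_0C)^r\big(tn^{-1/q}+n^{\sigma_r}\log^r(en)\big).
\end{equation}
For $r=1$ this is Lemma~\ref{lem:step} with $N=n$. Assume~\eqref{eq:induction} for some $r$, and apply the lemma with $N=\lceil n^{2\sigma_{r+1}}\rceil\le n$. Since $h\lesssim\sqrt N\log(en)$ and $\lfloor n/N\rfloor\ge n/(2N)$, we get
\[
\lambda(t,n)\lesssim n^{\sigma_{r+1}}\log(en)+C(K_0C)^r\big(tn^{-1/q}+N^{-\eta_r}n^{\sigma_r}\log^{r+1}(en)\big).
\]
As $N^{-\eta_r}n^{\sigma_r}\le n^{\sigma_{r+1}}$, this proves~\eqref{eq:induction} for $r+1$ if $K_0$ is large enough.

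Now let $C=C_q(X)$ and $f:\Z_m^n\to X$. Let $U$ be a uniformly random signed permutation, and define an admissible seminorm by
\[
\|\mu\|=\Big(\E_{U,x}\Big\|\sum_{y\in\Z^n}\mu(y)f(x+Uy)\Big\|_X^q\Big)^{1/q}.
\]
The function $w(v)=\|\delta_v-\delta_0\|$ is subadditive and invariant under signed permutations. The left hand side of~\eqref{eq:metric} equals $n\,w(\frac m2e_1)^q$, and the expectation on its right hand side equals $E^q$, where $E=(\E_\e w(\e)^q)^{1/q}$.

Fix $v\in\{-1,0,1\}^n$ and choose triples $(\e_j^1,\e_j^2,\e_j^3)$, independently for $j\in[n]$, as follows. If $v_j=0$, randomly permute $(1,0,-1)$. Otherwise choose uniformly one of the four triples $\pm(1,0,0)$, $\pm(1,1,-1)$, and randomly permute it. Each of $\e^1,\e^2,\e^3$ is then uniform on $\{-1,0,1\}^n$, and their sum agrees with $v$ up to the signs of the coordinates. Hence $w(v)\le3E$. It follows that $w(\frac m2e_1)\le3E\lambda(\frac m2,n)$, so $\Gamma_q(X;n,m)\le3n^{1/q}\lambda(\frac m2,n)/m$. Now use~\eqref{eq:induction}.
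\end{proof}

\section{Proof of Lemma~\ref{lem:step}}\label{sec:step}

Fix an admissible seminorm that satisfies~\eqref{eq:normalized}.

\subsection{Passing to $\R^n$}
Let $\pi_u(x)=\lfloor x+u\rfloor$, where the integer part is taken coordinatewise. For a finite signed Borel measure $\mu$ on $\R^n$, set
\[
\|\mu\|_*=\Big(\int_{[0,1)^n}\|(\pi_u)_\#\mu\|^q\,du\Big)^{1/q}.
\]
This seminorm agrees with $\|\cdot\|$ on $\ell_1(\Z^n)$ and satisfies~\eqref{eq:cotype} with constant $C$. The integrand is $\Z^n$-periodic in $u$, so $\|\cdot\|_*$ is invariant under all translations of $\R^n$. It is also invariant under signed permutations, since $\lfloor-a+b\rfloor=-\lfloor a+1-b\rfloor$ when $a-b\notin\Z$. By Minkowski's inequality, convolution with a probability measure does not increase $\|\cdot\|_*$. Finally,~\eqref{eq:normalized} gives
\begin{equation}\label{eq:coarse}
\|\delta_v-\delta_0\|_*\le1+\|v\|_\infty\qquad(v\in\R^n).
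\end{equation}

\subsection{Smoothing along blocks}
Choose disjoint sets $I_1,\dots,I_N\subseteq[n]$ of size $\lfloor n/N\rfloor$, with $1\in I_1$. Let $v_i=\mathbf 1_{I_i}$, let $\gamma_{i,s}$ be the law of $sgv_i$, and put
\[
\nu=\gamma_{2,\sqrt N}*\dots*\gamma_{N,\sqrt N}
\]
(so $\nu=\delta_0$ if $N=1$). By~\eqref{eq:coarse},
\begin{equation}\label{eq:approx}
\|\nu-\delta_0\|_*\le1+\sqrt N\,\E\max_{i\le N}|g_i|\lesssim h .
\end{equation}
We claim that for $1\le s\le\sqrt N$ and $a\in\R$,
\begin{equation}\label{eq:slope}
\big\|(\delta_{av_1}-\delta_0)*\gamma_{1,s}*\nu\big\|_*\le3C|a|s^{-2/q}.
\end{equation}

Let $L=\lceil s^2\rceil\le N$ and $\xi=s\sum_{i=1}^Lg_iv_i$, and let $\gamma$ be the law of $\xi$. For $i\in[L]$, the derivative of $a\mapsto\delta_{av_i}*\gamma$ at $a=0$, in total variation, is the measure $\mu_i=s^{-1}\E[g_i\delta_\xi]$. Fix $\e\in\{-1,1\}^L$, and put $v=\sum_i\e_iv_i$ and $g=L^{-1/2}\sum_i\e_ig_i$. Then $\xi=sL^{-1/2}gv+\xi'$, where $\xi'$ is independent of $g$. Therefore
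\[
\Big\|\sum_{i=1}^L\e_i\mu_i\Big\|_*=\frac{\sqrt L}s\big\|\E\big[g(\delta_\xi-\delta_{\xi'})\big]\big\|_*\le\frac{\sqrt L}s\,\E\Big[|g|\Big(1+\frac{s|g|}{\sqrt L}\Big)\Big]\le3 .
\]
By symmetry the $\mu_i$ have equal seminorms, so cotype gives $\|\mu_1\|_*\le3CL^{-1/q}$. Integrating, $\|(\delta_{av_1}-\delta_0)*\gamma\|_*\le3C|a|s^{-2/q}$. Since $\gamma_{1,s}*\nu$ is the convolution of $\gamma$ with a probability measure,~\eqref{eq:slope} follows.

Next we remove the smoothing in the first block. Since $\gamma_{1,2s}=\gamma_{1,s}*\gamma_{1,\sqrt3s}$, averaging~\eqref{eq:slope} over $a=\sqrt3sg$ gives
\[
\|(\gamma_{1,2s}-\gamma_{1,s})*\nu\|_*\le6Cs^{1-2/q}.
\]
Also $\|\gamma_{1,1}-\delta_0\|_*\le2$. If $s_*$ is the largest power of $2$ not exceeding $\sqrt N$, then telescoping yields
\[
\|(\gamma_{1,s_*}-\delta_0)*\nu\|_*\lesssim CN^{\frac12-\frac1q}\log(eN)\le ChN^{-1/q}.
\]
Together with~\eqref{eq:slope} for $s=s_*$ and $a=h$, this gives
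\begin{equation}\label{eq:gain}
\|(\delta_{hv_1}-\delta_0)*\nu\|_*\lesssim ChN^{-1/q}.
\end{equation}

\subsection{Restricting to the first block}
For $\mu\in\ell_1(\Z^{I_1})$, let $\widetilde\mu$ be its image under the map $x\mapsto2hx\in\R^n$, and set $\|\mu\|'=\|\widetilde\mu*\nu\|_*$. The measure $\nu$ is carried by vectors that vanish on $I_1$. Hence $\|\cdot\|'$ is admissible, and~\eqref{eq:gain} remains true when $v_1$ is replaced by any vector in $\{-1,1\}^{I_1}$. If $v\in\{-1,0,1\}^{I_1}$, then $2v$ is a sum of two such vectors, so $\|\delta_v-\delta_0\|'\lesssim ChN^{-1/q}$. With $t'=\lfloor t/(2h)\rfloor$, we conclude from~\eqref{eq:approx} that
\[
\|\delta_{te_1}-\delta_0\|\le2h+2\|\nu-\delta_0\|_*+\|\delta_{t'e_1}-\delta_0\|'\lesssim h+ChN^{-1/q}\lambda\big(t',\lfloor n/N\rfloor\big).\qed
\]

\section{Lower bounds}\label{sec:lower}

In this section the constants in $\lesssim$ and $\gtrsim$ may depend on $q$, but on nothing else. We put $\alpha=1-2/q$, and $\e$ denotes a uniformly random vector of signs.

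\subsection{Two lemmas on H\"older functions}
For a Borel function $F$ on a metric space $(\M,d)$, write
\[
\|F\|_d=\max\Big\{\sup_z|F(z)|,\ \sup_{z\ne z'}\frac{|F(z)-F(z')|}{d(z,z')^\alpha}\Big\}.
\]
When $q=2$ the metric plays no role, and $\|F\|_d\le2\sup|F|$.

\begin{lemma}\label{lem:lift}
Let $F_1,\dots,F_k:\M\to\R$ have finite norms, and put
\[
W=\sup_{z\in\M}\ \sum_{i:\,F_i(z)\ne0}\|F_i\|_d^{q'}.
\]
There are functions $F_\e$, $\e\in\{-1,1\}^k$, such that $\E_\e[\e_iF_\e]=F_i$ for all $i$, and $\|F_\e\|_d\lesssim W^{1/q'}$ for all $\e$. Moreover, each $F_\e$ vanishes wherever all the $F_i$ vanish.
\end{lemma}

We call $(F_\e)$ a \emph{lift} of $(F_i)$.

\begin{proof}
We may assume that $W=1$ and $a_i=\|F_i\|_d\in(0,1]$. For $v$ in the unit ball of $\ell_2^k$, let
\[
\Theta_\e(v)=\operatorname{Im}\prod_{i=1}^k\big(1+\sqrt{-1}\,\e_iv_i\big).
\]
Then $\Theta_\e(0)=0$ and $\E_\e[\e_i\Theta_\e(v)]=v_i$. On this ball, $\Theta_\e$ and its first partial derivatives are bounded by $\sqrt e$. If $q=2$, take $F_\e=\Theta_\e(F_1,\dots,F_k)$.

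Let $q>2$. For $F\ge0$ with $\|F\|_d\le1$ and $t>0$, the function
\[
F^t(z)=\inf_{z'}\{F(z')+t^{\alpha-1}d(z,z')\}
\]
is $t^{\alpha-1}$-Lipschitz and satisfies $0\le F^t\le F\le F^t+t^\alpha$. Apply this with $t=1,\frac12,\frac14,\dots$ to the positive and negative parts of $F_i/a_i$, and take successive differences. We obtain $F_i=\sum_{j\ge0}F_{i,j}$, where $F_{i,j}$ vanishes wherever $F_i$ does and
\[
|F_{i,j}|\lesssim a_i2^{-j\alpha},\qquad\operatorname{Lip}(F_{i,j})\lesssim a_i2^{j(1-\alpha)}.
\]
Put $F_{i,j}=0$ for $j<0$. Choose integers $j_i\ge0$ with $2^{-j_i}\le a_i^{q'/2}<2^{1-j_i}$, and let $v_j=(F_{i,j-j_i})_{i=1}^k$. Because $2-q'\alpha=q'$ and $1+q'(1-\alpha)/2=q'$, the assumption $W=1$ gives
\[
\|v_j(z)\|_2\le c2^{-j\alpha},\qquad\|v_j(z)-v_j(z')\|_1\le c2^{j(1-\alpha)}d(z,z'),
\]
for some $c\lesssim1$. Define $F_\e=\sum_{j\ge0}c2^{-j\alpha}\Theta_\e(c^{-1}2^{j\alpha}v_j)$. Then $\E_\e[\e_iF_\e]=F_i$ and $|F_\e|\lesssim1$, the vanishing property holds, and
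\[
|F_\e(z)-F_\e(z')|\lesssim\sum_{j\ge0}\min\big\{2^{-j\alpha},2^{j(1-\alpha)}d(z,z')\big\}\lesssim d(z,z')^\alpha .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $F:\R^n\to\R$ be Borel, with $|F(u)-F(u')|\le\|u-u'\|_\infty^\alpha$ for $u\ne u'$, and let $PF(x)=\E F(x+G)$. Then for all $x,h\in\R^n$,
\[
|PF(x+h)-PF(x)|\le\min\big\{|\supp h|^{1/q}\|h\|_\infty,\ (1+\log_2n)\|h\|_q\big\}.
\]
If $F$ depends only on the coordinates in $J\subseteq[n]$, then $h$ may be replaced on the right by its restriction to $J$.
\end{lemma}

\begin{proof}
Let $v=h/\|h\|_2$ and write $G=gv+G^\perp$, with $G^\perp$ independent of $g$. Then
\[
|\partial_hPF(x)|=\|h\|_2\big|\E\big[g\big(F(x+G)-F(x+G^\perp)\big)\big]\big|\le\|h\|_2^{1-\alpha}\|h\|_\infty^\alpha\le|\supp h|^{1/q}\|h\|_\infty .
\]
This is the first bound. For the second, order the coordinates of $h$ by decreasing modulus and split them into consecutive groups of sizes $1,2,4,\dots$. In the group of size (at most) $2^i$, every entry has modulus at most $2^{-i/q}\|h\|_q$. Apply the first bound to each group. The last assertion is clear.
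\end{proof}

\subsection{The seminorms}
Fix $T\ge1$, $r\in\N$ and $0<\eta<\eta_r$. From now on $n$ is large in terms of $q,T,r,\eta$, and $m\le n^{1/2+\eta}$ is even. In particular $m\le n$. Put
\[
\kappa=\frac{n^{1/q}}m,\qquad V=\{\cos(2\pi t/m):t\in\Z_m\}^n\subseteq[-1,1]^n .
\]
Choose $\tau=\tau(q,r,\eta)>0$ so small that $(\eta+(2+\frac q2)\tau)/\eta_r\le1-q\tau$, and let $\rho=n^\tau$. Starting from $s_0=b_0=1$ and $R_0=2+\log n$, define for $0\le\ell<r$,
\begin{gather}
\beta_\ell=s_\ell^{-\alpha/2}n^{-\eta}\rho^{-q/2},\qquad s_{\ell+1}=s_\ell\,(\rho^2/\beta_\ell)^q,\label{eq:parameters}\\
b_{\ell+1}=b_\ell^2\lceil\log n\rceil,\qquad R_{\ell+1}=3R_\ell+2b_{\ell+1}.\notag
\end{gather}
Thus $s_{\ell+1}=s_\ell^{q/2}(n^\eta\rho^{2+q/2})^q$, and by~\eqref{eq:eta} we have $s_\ell=(n^\eta\rho^{2+q/2})^{1/\eta_\ell}$ for $\ell\ge1$. Consequently
\begin{equation}\label{eq:sizes}
s_\ell\le n\rho^{-q}\quad(\ell\le r),\qquad 1/n\le\beta_\ell\le1\quad(\ell<r).
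\end{equation}
The numbers $b_\ell,R_\ell$ are bounded by a power of $\log n$ that depends only on $r$.

Let $\omega$ be uniform on $[n]^n$ and independent of $G,G'$, and set
\begin{equation}\label{eq:Lambda}
\Lambda x=\Lambda_\omega x=\rho^{-1}\big((n/\omega_j)^{1/q}x_j\big)_{j=1}^n .
\end{equation}
For $x\in[-2,2]^n$ and $R\ge2/\rho$ we have
\begin{equation}\label{eq:weights}
\E\|\Lambda x\|_q^q\le(1+\log n)\frac{\|x\|_q^q}{\rho^q},\qquad\Pb\big(\|\Lambda x\|_\infty\le R\big)\le\exp\Big(1-\frac{\|x\|_q^q}{(\rho R)^q}\Big).
\end{equation}
The first estimate is immediate. For the second, the coordinates of $\Lambda x$ are independent, and the $j$th one has modulus greater than $R$ with probability at least $|x_j|^q/(\rho R)^q-1/n$.

We consider families $F=(F_\omega)$ of bounded Borel functions on $\R^n\times\R^n$, and we often suppress the index $\omega$. Each family defines two functions on $V$:
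\[
\Sm F(x)=\E F_\omega(x+G,\Lambda_\omega x+G'),\qquad\Sm'F(x)=\E F_\omega(x,\Lambda_\omega x+G').
\]
We use the following metrics on $\R^n\times\R^n$, where $0\le\ell<r$:
\begin{align*}
d\big((u,y),(u',y')\big)&=\|u-u'\|_\infty+\|y-y'\|_\infty,\\
d_\ell\big((u,y),(u',y')\big)&=\beta_\ell^{-1}s_\ell^{1/q}\|u-u'\|_\infty+\beta_\ell^{-1/\alpha}\|y-y'\|_\infty .
\end{align*}
If $q=2$, take $d_\ell=d$. Below, $\dist$ refers to the $\ell_\infty$ distance.

For $0\le\ell\le r$, let $\K_\ell$ consist of the families $F$ for which there are sets $J\subseteq[n]$ and $Z\subseteq V$, independent of $\omega$, with $|J|\le s_\ell$ and $|Z|\le b_\ell$, such that for every $\omega$:
\begin{itemize}
\item $\|F_\omega\|_d\le1$;
\item $F_\omega(u,y)$ depends only on $y$ and $(u_j)_{j\in J}$;
\item $F_\omega(u,y)=0$ if $\dist(y,\Lambda_\omega Z)>R_\ell$.
\end{itemize}
For $\mu\in\R^V$, write $\langle\phi,\mu\rangle=\sum_{x\in V}\phi(x)\mu(x)$ and $\|\mu\|_{\TV}=\sum_{x\in V}|\mu(x)|$, and define
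\begin{align*}
\|\mu\|_{(\ell)}&=\sup\{\langle\Sm F,\mu\rangle:F\in\K_\ell\},\\
\|\mu\|_A&=\sup\{\langle\Sm F,\mu\rangle:\E_\omega\|F_\omega\|_d^2\le1\},\\
\|\mu\|_{B,\ell}&=\beta_\ell\sup\{\langle\Sm'F,\mu\rangle:\E_\omega\|F_\omega\|_{d_\ell}^2\le1\}.
\end{align*}
These are seminorms, and $\|\mu\|_{(\ell)}\le\|\mu\|_A$.

Given $\mu_1,\dots,\mu_k\in\R^V$, write $\mu_\e=\sum_i\e_i\mu_i$. If $(F_\e)$ is a lift of $(F_i)$ for each $\omega$, then
\begin{equation}\label{eq:duality}
\sum_i\langle\Sm F_i,\mu_i\rangle=\E_\e\langle\Sm F_\e,\mu_\e\rangle,
\end{equation}
and the same holds for $\Sm'$.

\begin{lemma}\label{lem:basic}
Each of the seminorms $\|\cdot\|_A$, $\|\cdot\|_{B,\ell}$, $\|\cdot\|_{\TV}$ satisfies
\begin{equation}\label{eq:first moment}
\Big(\sum_i\|\mu_i\|^q\Big)^{1/q}\lesssim\E_\e\|\mu_\e\|.
\end{equation}
Moreover, if $x,x'\in V$ and $\|x-x'\|_\infty\le2\pi/m$, then
\begin{equation}\label{eq:edges}
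\|\delta_x-\delta_{x'}\|_A\lesssim\kappa,\qquad\|\delta_x-\delta_{x'}\|_{(\ell)}\lesssim\frac{\kappa\log^2n}\rho,\qquad\|\delta_x-\delta_{x'}\|_{B,\ell}\lesssim\frac{\kappa\log^2n}\rho .
\end{equation}
\end{lemma}

\begin{proof}
For $\|\cdot\|_{\TV}$, inequality~\eqref{eq:first moment} follows from Khintchine's inequality. For $\|\cdot\|_A$, take $a_i\ge0$ with $\sum_ia_i^{q'}=1$ and families $F_i$ with $\E_\omega\|F_i\|_d^2\le1$. The lift of $(a_iF_i)$ from Lemma~\ref{lem:lift} satisfies
\[
\E_\omega\|F_\e\|_d^2\lesssim\E_\omega\Big(\sum_ia_i^{q'}\|F_i\|_d^{q'}\Big)^{2/q'}\le1,
\]
by Jensen's inequality. By~\eqref{eq:duality}, $\sum_ia_i\langle\Sm F_i,\mu_i\rangle\lesssim\E_\e\|\mu_\e\|_A$. Now take the supremum over the $a_i$ and $F_i$. The proof for $\|\cdot\|_{B,\ell}$ is identical.

To prove~\eqref{eq:edges}, replace $x$ by $x'$ in one argument of $F$ at a time. By Lemma~\ref{lem:gauss}, the Cauchy--Schwarz inequality and~\eqref{eq:weights}, in all three cases the second argument contributes
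\[
\lesssim\log n\cdot\big(\E\|\Lambda(x-x')\|_q^q\big)^{1/q}\lesssim\frac{\kappa\log^2n}\rho .
\]
By Lemma~\ref{lem:gauss}, the first argument contributes $\lesssim n^{1/q}/m=\kappa$ to $\|\cdot\|_A$, and $\lesssim s_\ell^{1/q}/m\le\kappa/\rho$ to $\|\cdot\|_{(\ell)}$. By the H\"older condition and~\eqref{eq:parameters}, its contribution to $\|\cdot\|_{B,\ell}$ is
\[
\lesssim\beta_\ell\Big(\frac{s_\ell^{1/q}}{\beta_\ell m}\Big)^\alpha=\frac{(mn^{-\eta})^{2/q}}{\rho m}\le\frac\kappa\rho .\qedhere
\]
\end{proof}

The heart of the construction is the following lemma, which we prove in Section~\ref{sec:chain}.

\begin{lemma}\label{lem:chain}
For $0\le\ell<r$ and $\mu_1,\dots,\mu_k\in\R^V$,
\[
\Big(\sum_i\|\mu_i\|_{(\ell)}^q\Big)^{1/q}\lesssim\E_\e\Big[\|\mu_\e\|_{(\ell+1)}+\frac{\|\mu_\e\|_A}{(\log n)^{1/4}}+(\log n)\|\mu_\e\|_{B,\ell}+\frac{\|\mu_\e\|_{\TV}}{n^3}\Big].
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:lower}}
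Let $Y$ be $\R^V$ with the norm
\[
\|\mu\|_Y=\sum_{\ell=0}^rT^{r+1-\ell}\|\mu\|_{(\ell)}+\|\mu\|_A+\sqrt\rho\sum_{\ell=0}^{r-1}\|\mu\|_{B,\ell}+\frac{\|\mu\|_{\TV}}{n^2}.
\]
We bound $(\sum_i\|\mu_i\|_Y^q)^{1/q}$ term by term. For $\|\cdot\|_{(\ell)}$ with $\ell<r$ we use Lemma~\ref{lem:chain}. For the other terms we use $\|\cdot\|_{(r)}\le\|\cdot\|_A$ and~\eqref{eq:first moment}. Since $n$ is large, $rT^{r+1}\le(\log n)^{1/4}$ and $T^{r+1}\log n\le\sqrt\rho$. Hence
\[
\Big(\sum_i\|\mu_i\|_Y^q\Big)^{1/q}\lesssim T\,\E_\e\|\mu_\e\|_Y,
\]
and so $C_q(Y)\lesssim T$.

Define $f:\Z_m^n\to Y$ by $f(z)=\delta_{x(z)}$, where $x(z)=(\cos(2\pi z_j/m))_{j=1}^n$. By~\eqref{eq:edges} and $\kappa\ge1/n$, for large $n$ we have
\begin{equation}\label{eq:short}
\|f(z+v)-f(z)\|_Y\lesssim\kappa\qquad(z\in\Z_m^n,\ v\in\{-1,0,1\}^n).
\end{equation}
Fix $z$ and $j$. Put $x=x(z)$ and $x'=x(z+\frac m2e_j)=x-2x_je_j$. The family
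\[
F_\omega(u,y)=\tfrac12\sin(u_j)\min\big\{1,(R_0-\|y-\Lambda_\omega x\|_\infty)_+\big\}
\]
belongs to $\K_0$, with $J=\{j\}$ and $Z=\{x\}$. With probability $1-o(1)$ we have $\|G'\|_\infty\le\log n$ and $\|\Lambda(x-x')\|_\infty\le1$. In that event the last factor equals $1$ at both $y=\Lambda x+G'$ and $y=\Lambda x'+G'$. Since $\E\sin(x_j+g)=e^{-1/2}\sin x_j$, it follows that
\[
|\Sm F(x)-\Sm F(x')|=(1-o(1))e^{-1/2}|\sin x_j|\ge|x_j|/3 .
\]
Thus $\|f(z+\frac m2e_j)-f(z)\|_Y\ge T^{r+1}|\cos(2\pi z_j/m)|/3$. The mean of $\cos^2(2\pi z_j/m)$ is at least $\frac12$, so the left hand side of~\eqref{eq:metric} is $\gtrsim nT^{q(r+1)}$. By~\eqref{eq:short}, the right hand side is $\lesssim\Gamma^qm^q\kappa^q=\Gamma^qn$. Therefore $\Gamma_q(Y;n,m)\gtrsim T^{r+1}$.

Finally, let $X$ be the $\ell_q$-sum of the spaces $Y$ over all $r$, all rational $\eta\in(0,\eta_r)$, and all permitted $n$ and $m$. Then $C_q(X)\lesssim T$, and $X$ has the required property.\qed

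\subsection{Proof of Lemma~\ref{lem:chain}}\label{sec:chain}
Let $a_i\ge0$ be such that the numbers $p_i=a_i^{q'}$ sum to $1$. Let $F_i\in\K_\ell$, with associated sets $J_i,Z_i$. It suffices to bound $\sum_ia_i\langle\Sm F_i,\mu_i\rangle$ by the right hand side of the asserted inequality. We split each $\Sm F_i$ into three parts.

\medskip\noindent{\em Step 1: the part away from the popular centers.}
Sample $k_0=b_\ell\lceil\log n\rceil$ indices independently according to $(p_i)$, and independently of $\omega$. Let $Z$ be the union of the corresponding sets $Z_i$, so that $|Z|\le b_{\ell+1}$. Define
\[
W_\omega=\sup\Big\{\sum_{i:\,\dist(y,\Lambda Z_i)\le R_\ell}p_i\ :\ y\in\R^n,\ \dist(y,\Lambda Z)>3R_\ell\Big\}.
\]
For $z\in V$, let $w(z)$ be the sum of the $p_i$ over those $i$ with $\dist(\Lambda z,\Lambda Z_i)\le2R_\ell$. Call $z$ \emph{uncovered} if $\dist(\Lambda z,\Lambda Z)>2R_\ell$. For fixed $\omega$, this has probability $(1-w(z))^{k_0}$.

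Suppose that $\dist(y,\Lambda Z)>3R_\ell$, and let $I=\{i:\dist(y,\Lambda Z_i)\le R_\ell\}$. For each $i\in I$ there is $z\in Z_i$ with $\|y-\Lambda z\|_\infty\le R_\ell$. This $z$ is uncovered, and $w(z)\ge\sum_{i'\in I}p_{i'}$. Hence
\[
W_\omega^2\le\sum_ip_i\sum_{z\in Z_i}w(z)\mathbf 1_{\{z\text{ is uncovered}\}}.
\]
Since $w(1-w)^{k_0}\le1/k_0$ on $[0,1]$, the expectation of the right hand side over the sample is at most $b_\ell/k_0$. We can therefore fix a set $Z$, not depending on $\omega$, for which $\E_\omega W_\omega^2\le1/\log n$.

Order $Z$ arbitrarily. For $c\in Z$ put
\[
\psi_c(y)=\min\Big\{1,\frac{(R_{\ell+1}-\|y-\Lambda c\|_\infty)_+}{2b_{\ell+1}}\Big\},\qquad\chi_c=\max_{c'\le c}\psi_{c'}-\max_{c'<c}\psi_{c'},
\]
where an empty maximum is $0$. Let $\chi=\sum_c\chi_c=\max_c\psi_c$. Then $0\le\chi_c\le\psi_c$, and $\chi(y)=1$ if $\dist(y,\Lambda Z)\le3R_\ell$. Moreover, for $y\ne y'$,
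\begin{equation}\label{eq:partition}
\sum_{c\in Z}|\chi_c(y)-\chi_c(y')|\le\min\{2,\|y-y'\|_\infty\}\le2\|y-y'\|_\infty^\alpha .
\end{equation}
We regard $\chi$ as a function of the second variable $y$. By~\eqref{eq:partition}, $\|(1-\chi)F_i\|_d\le3$. So Lemma~\ref{lem:lift} gives a lift of $(a_i(1-\chi)F_i)$ of norm $\lesssim W_\omega^{1/q'}$. As $\E W_\omega^{2/q'}\le\E W_\omega\le(\log n)^{-1/2}$, identity~\eqref{eq:duality} yields
\begin{equation}\label{eq:part1}
\sum_ia_i\big\langle\Sm((1-\chi)F_i),\mu_i\big\rangle\lesssim(\log n)^{-1/4}\,\E_\e\|\mu_\e\|_A .
\end{equation}

\medskip\noindent{\em Step 2: the popular coordinates.}
Let
\[
J=\Big\{j\in[n]:\sum_{i:\,j\in J_i}p_i\ge\frac{s_\ell}{s_{\ell+1}}\Big\}.
\]
Since $|J_i|\le s_\ell$, we have $|J|\le s_{\ell+1}$. Write $[u,c]$ for the vector that agrees with $u$ on $J$ and with $c$ off $J$, and define
\[
H_i(u,y)=\sum_{c\in Z}\chi_c(y)\,\E_GF_i\big([u,c+G],y\big).
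\]
By~\eqref{eq:partition}, $\|H_i\|_d\le3$. Also, $H_i$ depends only on $y$ and $(u_j)_{j\in J}$, and it vanishes if $\dist(y,\Lambda Z)>R_{\ell+1}$. Apply Lemma~\ref{lem:lift} to $(a_iH_i)$ on the metric space $\R^J\times\R^n$. The resulting lift lies in a bounded multiple of $\K_{\ell+1}$, and therefore
\begin{equation}\label{eq:part2}
\sum_ia_i\langle\Sm H_i,\mu_i\rangle\lesssim\E_\e\|\mu_\e\|_{(\ell+1)} .
\end{equation}

\medskip\noindent{\em Step 3: the remainder is usually small.}
Let $P$ act on the first variable, and write $\beta=\beta_\ell$. Put
\[
D_i(x,y)=\sum_{c\in Z}\chi_c(y)\big(PF_i(x,y)-PF_i([x,c],y)\big),\qquad Q=\Big(\sum_ip_i|D_i|^q\Big)^{1/q}.
\]
By construction,
\begin{equation}\label{eq:split}
\Sm F_i=\Sm((1-\chi)F_i)+\Sm H_i+\Sm'D_i .
\end{equation}
We have $|D_i|\le2$. By Lemma~\ref{lem:gauss} and~\eqref{eq:partition}, each $D_i$ satisfies
\begin{equation}\label{eq:modulus}
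|D_i(x,y)-D_i(x',y')|\lesssim s_\ell^{1/q}\|x-x'\|_\infty+\|y-y'\|_\infty^\alpha ,
\end{equation}
and hence so does $Q$. Lemma~\ref{lem:gauss} and Jensen's inequality also give
\[
|D_i(x,y)|^q\lesssim(\log n)^q\sum_{c\in Z}\chi_c(y)\sum_{j\in J_i\setminus J}|x_j-c_j|^q .
\]
Multiply by $p_i$ and sum over $i$. By the definition of $J$, and since $s_\ell/s_{\ell+1}=(\beta/\rho^2)^q$,
\begin{equation}\label{eq:Q}
Q(x,y)\lesssim\frac{\beta\log n}{\rho^2}\max\{\|x-c\|_q:c\in Z,\ \chi_c(y)>0\}.
\end{equation}

Fix $x\in V$ and let $R=R_{\ell+1}+\log n$. By~\eqref{eq:weights} and a union bound, the following two statements hold together with probability at least $1-n^{-3}$. First, $\|G'\|_\infty\le\log n$. Second, every $c\in Z$ with $\|x-c\|_q\ge\rho R\log n$ satisfies $\|\Lambda(x-c)\|_\infty>R$. In that event $\chi_c(\Lambda x+G')=0$ for all such $c$, so~\eqref{eq:Q} gives $Q(x,\Lambda x+G')\lesssim\beta R\log^2n/\rho$. Since $n$ is large, we conclude that
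\begin{equation}\label{eq:small}
\Pb\big(Q(x,\Lambda x+G')>\beta\big)\le n^{-3}\qquad(x\in V).
\end{equation}

\medskip\noindent{\em Step 4: lifting the remainder.}
Let $\zeta(s)=\min\{1,(2-s)_+\}$. For integers $0\le t\le2/\beta$, define
\[
\phi_t(s)=\sgn(s)\min\{1,(|s|-t)_+\},\qquad E_{i,t}=\phi_t(D_i/\beta)\,\zeta(Q/\beta).
\]
Then $D_i\zeta(Q/\beta)=\beta\sum_tE_{i,t}$. The functions $\phi_t$ and $\zeta$ are $1$-Lipschitz and bounded by $1$. So~\eqref{eq:modulus} and the definition of $d_\ell$ give $\|E_{i,t}\|_{d_\ell}\lesssim1$.

If $E_{i,t}\ne0$ at some point, then $|D_i|>t\beta$ and $Q<2\beta$ there. By Markov's inequality, at every point the sum of the $p_i$ over such $i$ is $\lesssim(t+1)^{-q}$. Lemma~\ref{lem:lift} therefore provides a lift of $(a_iE_{i,t})_i$ whose $d_\ell$-norm is $\lesssim(t+1)^{-q/q'}\le(t+1)^{-1}$. Summing over $t$, and using $2/\beta\le2n$, we obtain
\begin{equation}\label{eq:part3}
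\sum_ia_i\big\langle\Sm'(D_i\zeta(Q/\beta)),\mu_i\big\rangle\lesssim(\log n)\,\E_\e\|\mu_\e\|_{B,\ell}.
\end{equation}
Finally,~\eqref{eq:small} shows that $|\Sm'(D_i(1-\zeta(Q/\beta)))|\le2n^{-3}$ on $V$. By H\"older's inequality and~\eqref{eq:first moment},
\begin{equation}\label{eq:part4}
\sum_ia_i\big\langle\Sm'\big(D_i(1-\zeta(Q/\beta))\big),\mu_i\big\rangle\lesssim n^{-3}\,\E_\e\|\mu_\e\|_{\TV}.
\end{equation}
In view of~\eqref{eq:split}, adding~\eqref{eq:part1}, \eqref{eq:part2}, \eqref{eq:part3} and~\eqref{eq:part4} proves Lemma~\ref{lem:chain}.\qed

\begin{thebibliography}{99}

\bibitem{And17} A.~Andoni. High frequency moments via max-stability. In \emph{Proc. IEEE ICASSP}, 2017.

\bibitem{Beg99} B.~Begun. A remark on almost extensions of Lipschitz functions. \emph{Israel J. Math.} 109 (1999), 151--155.

\bibitem{Bou87} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In \emph{Geometrical aspects of functional analysis (1985/86)}, Lecture Notes in Math. 1267, 157--167. Springer, 1987.

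\bibitem{CL26} L.~Cheng and C.~Liu. A coarsely and uniformly universal Banach space with finite cotype. arXiv:2612.09743, 2026.

\bibitem{CWX26} Q.~Cheng, Y.~Wang and B.~Xiang. Sharp metric cotype inequalities for $L_1$ via nonlinear cut smoothing. arXiv:2609.08749, 2026.

\bibitem{EMN19} A.~Eskenazis, M.~Mendel and A.~Naor. Nonpositive curvature is not coarsely universal. \emph{Invent. Math.} 217 (2019), 833--886.

\bibitem{GMN11} O.~Giladi, M.~Mendel and A.~Naor. Improved bounds in the metric cotype inequality for Banach spaces. \emph{J. Funct. Anal.} 260 (2011), 164--194.

\bibitem{Hei01} J.~Heinonen. \emph{Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem{JLW26} Y.~Jiao, S.~Luo and L.~Wu. The sharp scale inequality for the Schatten trace class. arXiv:2610.21445, 2026.

\bibitem{MP76} B.~Maurey and G.~Pisier. S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach. \emph{Studia Math.} 58 (1976), 45--90.

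\bibitem{MN08} M.~Mendel and A.~Naor. Metric cotype. \emph{Ann. of Math.} (2) 168 (2008), 247--298.

\bibitem{Nao12} A.~Naor. An application of metric cotype to quasisymmetric embeddings. In \emph{Metric and differential geometry}, Progr. Math. 297, 175--178. Birkh\"auser, 2012.

\end{thebibliography}

\end{document}
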